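\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\TN}{\mathcal N}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}
\title{Multi-soliton spacetimes\\ for the vacuum Einstein equations in five dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The Kaluza--Klein monopole is a smooth static soliton of the vacuum Einstein equations in dimension $1+4$. Given finitely many distinct velocities, we construct a smooth, future geodesically complete vacuum spacetime which splits at large time into monopoles and antimonopoles moving with these velocities. There is no restriction on the number of bodies, on their signs or on their relative speeds. We build a solution to infinite order, then solve backward from a sequence of times tending to infinity. The proof uses the kernel of the Lichnerowicz operator, modulation of the accelerations, a localized energy and finite speed of propagation.
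\end{abstract}

\noindent\textbf{Keywords.} Einstein equations, Kaluza--Klein monopole, multi-soliton, $N$-body problem.

\noindent\textbf{MSC2020.} 35Q76, 35C08, 35B40, 83C05, 83E15.

\section{Introduction}

We study the vacuum Einstein equations
\begin{equation}\label{eve}\tag{\textsc{eve}}
\Ric(g)=0
\end{equation}
for a Lorentzian metric $g$ in dimension five. Our solutions are invariant under a circle action. Away from a few points of space, they locally resemble the product of Minkowski space $(\R^{1+3},\eta)$ with a circle. This is the setting of Kaluza--Klein theory, where such metrics describe four-dimensional gravity coupled to a Maxwell field and a scalar field.

In this setting \eqref{eve} has a \emph{soliton}. The Taub--NUT space $\TN\simeq\R^4$ carries the complete hyperk\"ahler metric
\[
g_{\TN}=V|dy|^2+V^{-1}\Theta_\sigma^2,\qquad V=1+\frac1r,\qquad d\Theta_\sigma=\sigma*dV,\qquad\sigma=\pm1 .
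\]
Here $y:\TN\to\R^3$ is the Hopf map, $r=|y|$, and $\Theta_\sigma$ is a connection on the circle fibres, which have period $4\pi$. The fibre collapses smoothly at the point $r=0$, called the nut. The static metric $-d\tau^2+g_\TN$ solves \eqref{eve} and has neither horizon nor singularity. It is the \emph{Kaluza--Klein monopole} (or antimonopole, according to $\sigma$) of Sorkin \cite{So} and Gross and Perry \cite{GP}. Monopoles of one sign can stay at rest together \cite{GH}. Ruback \cite{Ru} described their slow motion formally, and Bizo\'n, Chmaj and Gibbons \cite{BCG} studied the stability of one monopole numerically. For the stability of the flat background, see \cite{HSW}.

The motion of several bodies under the Einstein equations has been studied at least since Einstein, Infeld and Hoffmann \cite{EIH}. One expects spacetimes in which $N$ bodies recede from each other forever with different velocities. The rigorous results known to us are of other kinds. Chru\'sciel, Corvino and Isenberg \cite{CCI} constructed $N$-body initial data. Stuart \cite{St} and Hintz \cite{Hi2} placed a small soliton or a small black hole along a geodesic of a given spacetime, on compact time intervals. With a positive cosmological constant, which drives the bodies out of causal contact, there are the explicit solutions of Kastor and Traschen \cite{KT} and the gluing construction of Hintz \cite{Hi1}. Dafermos, Holzegel and Rodnianski \cite{DHR} constructed spacetimes settling down to one black hole by solving backward from infinity.

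For dispersive equations, solutions which split into solitons are called \emph{multi-solitons}. Their construction backward in time goes back to Merle \cite{Me}, Martel \cite{Ma}, and Martel and Merle \cite{MM1}. Bellazzini, Ghimenti and Le Coz \cite{BGL} and C\^ote and Mu\~noz \cite{CM} adapted it to Lorentz-boosted solitons of Klein--Gordon equations. Algebraic tails were treated in \cite{KMR,MM2} and a quasilinear problem in \cite{MRT}. The closest work is that of Kadar \cite{Ka}, who constructed multi-solitons with $1/r$ tails for semilinear wave equations on $\R^{1+3}$. To our knowledge, no multi-soliton with distinct velocities has been constructed for the vacuum Einstein equations without cosmological constant.

Fix distinct velocities $v_1,\dots,v_N$ in the open unit ball of $\R^3$ and signs $\sigma_1,\dots,\sigma_N$. Let $u_j=\gamma_j(1,v_j)$ be the corresponding unit timelike vectors. Let $(\tau_j,y_j)$ be linear Lorentz coordinates with $\partial_{\tau_j}=u_j$, and let $r_j=|y_j|$. Denote by $g_j=-d\tau_j^2+g_\TN$ the monopole of sign $\sigma_j$ in these coordinates. In Section~\ref{s2} we define a five-manifold $M$, which is a circle bundle with connection $\Theta$ over $\{t>0\}\subset\R^{1+3}$ except that the circle collapses on the lines $r_j=0$. The superposition of the monopoles is the metric $\bar g$ on $M$ given by
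\begin{equation}\label{gbar}
\eta+\sum_{k}\frac{|dy_k|^2}{r_k}+\Big(1+\sum_k\frac1{r_k}\Big)^{-1}\Theta^2
\end{equation}
where all $r_j\ge2$, and by $g_j$ where $r_j\le1$. Put
\[
s=(t^2+|x|^2)^{1/2},\qquad \rho=1+\min_jr_j .
\]

\begin{theorem}\label{thm}
For any $N$, any distinct velocities and any signs, there exist $T_0$ and a smooth circle-invariant solution $g$ of \eqref{eve} on $M\cap\{t\ge T_0\}$ with the following properties.
\begin{enumerate}
\item For all $l\ge0$, we have $|\bar\nabla^l(g-\bar g)|\le C_l\,s^{-1}\rho^{1/4-l}$. In particular, for some $\delta>0$, the difference $g-g_j$ and its derivatives are $O(t^{-3/4})$ on the region $r_j\le\delta\tau_j$.
\item For some $c<1$ and all $l\ge0$, we have $|\bar\nabla^l(g-\bar g)|\le C_l\,s^{-3/2-l}$ where $|x|\ge ct$.
\item Every causal geodesic of $g$ is future complete.
\end{enumerate}
\end{theorem}

\begin{remark}
By the second property, the curvature is $O(s^{-3})$ in the wave zone, so these spacetimes emit no radiation. The long-range forces between the bodies are included: our coordinates follow the bodies, and the deviation from uniform motion is carried by $g-\bar g$.
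\end{remark}

\begin{remark}
We do not address uniqueness, stability or the behavior in the past. The theorem does not cover black holes, since the proof uses the absence of horizons and the positivity of the Lichnerowicz operator.
\end{remark}

Our strategy is the one of \cite{BGL}. We solve backward from times tending to infinity and prove uniform estimates with a sum of localized boosted energies. This functional is coercive up to the kernel of the linearized operator, and it is almost conserved up to a factor $1/t$. That factor causes a polynomial loss, which is harmless in \cite{BGL} because the solitons interact exponentially weakly. Here the interaction is of size $1/t$, so we first construct a metric $\hat g$ whose Ricci tensor decays faster than any power. For this we alternate between the flat wave operator and the static operator of each body, an idea taken from \cite{Hi2,Ka}.

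The static operator has a cokernel, which represents the force on the body. We remove it by accelerating the body in its own frame, where an acceleration $\alpha$ appears as the term $-2(\alpha\cdot y)d\tau^2$ in the metric. This device is familiar in the physics literature, see \cite{TH}. On Taub--NUT, the linearized Ricci tensor of this term is exactly a zero mode, namely the Hessian of $-\alpha\cdot y$. Hessians of approximate wave coordinates also provide the accurate zero modes needed in the energy estimate.

Section~\ref{s2} sets up the framework. Section~\ref{s3} proves Theorem~\ref{thm}, assuming the existence of $\hat g$ and the uniform estimates. Section~\ref{s4} studies the linearized operator of one monopole. We construct $\hat g$ in Section~\ref{s5} and prove the uniform estimates in Section~\ref{s6}. The Appendix treats the flat wave operator.

\section{Mathematical context}\label{s2}

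All tensors are invariant under the circle action. Constants may depend on the velocities. Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $C_j(a)=\{r_j<a\tau_j\}$ and fix $\delta\in(0,1/4)$ such that the cones $C_j(4\delta)$ are disjoint. We use the cutoffs
\[
\chi_j=\chi\Big(\frac{r_j}{\delta\tau_j}\Big),\qquad\tilde\chi_j=\chi\Big(\frac{2r_j}{\delta\tau_j}\Big),\qquad\zeta=1-\sum_j\chi(r_j).
\]
Note that $\chi_j=1$ on the support of $\tilde\chi_j$, and that $\rho\simeq s$ outside $\bigcup_jC_j(a)$ for any small $a>0$. Inside one cone we often drop the index $j$.

\paragraph{The manifold.}
Let $f_j$ be the pullback by $y_j$ of $\sigma_j*d(1/r)$, and let $f=\sum f_j$. Off the lines $r_j=0$, this two-form is closed and divergence free, with periods in $4\pi\mathbb Z$. It is thus the curvature of a connection $\Theta$ on a principal $\R/4\pi\mathbb Z$ bundle. On $C_j(4\delta)$, the radial homotopy in $y_j$ gives $f-f_j=db_j$, where the components of $b_j$ are smooth and homogeneous of degree $-1$. The cone minus its axis is simply connected. We may therefore identify the bundle over it with a part of $\R\times\TN$, so that $\Theta=\Theta_{\sigma_j}+b_j$. Adding the nuts gives $M$.

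For $r_j\le2$ we let $\bar g$ be $\chi(r_j)g_j$ plus $1-\chi(r_j)$ times \eqref{gbar}. We work at large $t$. There $\bar g$ is Lorentzian and $dt$ is uniformly timelike; for instance $g_j^{-1}(dt,dt)=\gamma_j^2(-1+|v_j|^2/V)\le-1$. The slices $M_t$ have uniformly bounded geometry. Norms of tensors are taken with $d\tau^2+g_\TN$ in the cones and with $dt^2+|dx|^2+\Theta^2$ outside.

\paragraph{Symbols.}
A tensor $w$ on $\TN$ belongs to $S^b$ if $|\nabla^aw|\lesssim(1+r)^{-b-a}$ for all $a$. A function of $\tau$, possibly with values in $S^b$, has \emph{order} $k$ if its $l$-th derivative is $O(\tau^{-k-l})$ for all $l$. A tensor $w$ on $M$ belongs to $\Sigma^{k,b}$ if
\[
|\partial_\tau^l\nabla_\TN^aw|\lesssim s^{-k-l}\rho^{-b-a}\ \text{ on each }C_j(3\delta),\qquad
|\partial^aw|\lesssim s^{-k-b-a}\ \text{ outside }\bigcup_jC_j(2\delta),
\]
for all $l$ and $a$. In the second condition we differentiate the components in the coframe $(dx^\mu,\Theta)$. Where all $r_j\ge1$, the first condition can also be read on components. A tensor is \emph{negligible} if it lies in $\Sigma^{k,0}$ for all $k$. These classes only concern large $s$, and we cut off the bounded region when needed.

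Indices add under products, and $\bar\nabla$ maps $\Sigma^{k,b}$ to $\Sigma^{k,b+1}$. Since $1\le\rho\lesssim s$,
\[
\Sigma^{k+\theta,b-\theta}\subset\Sigma^{k,b}\qquad\text{for }\theta\ge0 .
\]
For tensors supported where $\rho\simeq s$, only $k+b$ matters. A series with terms $w_n\in\Sigma^{k_n,b}$, where $k_n$ increases to infinity, has an asymptotic sum $\sum(1-\chi(s/R_n))w_n$, with $R_n$ growing fast enough.

\paragraph{Linearization.}
Let $\delta^*$ be the symmetrized covariant derivative, and put
\[
Bh=\dv h-\tfrac12d\operatorname{tr}h,\qquad \Rm(h)_{MN}=R_{MPNQ}h^{PQ},\qquad Lh=\nabla^P\nabla_Ph+2\Rm(h).
\]
We use the following standard formulas, see \cite{Be}. Up to terms of the form $\Ric\cdot h$,
\begin{equation}\label{lin}
D\Ric(h)=-\tfrac12Lh+\delta^*Bh .
\end{equation}
We have $B\Ric=0$, and $2B\delta^*G=\nabla^P\nabla_PG+\Ric(G)$ for a one-form $G$. For a function $\varphi$, we have $L\nabla^2\varphi=\nabla^2(\nabla^P\nabla_P\varphi)$ up to terms containing $\Ric$ or $\nabla\Ric$.

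Where all $r_j\ge1$, we have $\bar g-\eta-\Theta^2\in\Sigma^{0,1}$ and $f\in\Sigma^{0,2}$. Hence, on components, the operator $L$ of $\bar g$ is
\begin{equation}\label{far}
\bar L=\Box+\Sigma^{0,1}\partial^2+\Sigma^{0,2}\partial+\Sigma^{0,3},\qquad\Box=-\partial_t^2+\Delta_x .
\end{equation}
The same holds for $\bar\nabla^P\bar\nabla_P$, and for the operators of $g_j$. It also holds for $D\Ric$, with $\Box$ replaced by the linearized Ricci operator $R_0$ of the flat space $\R^{1+3}\times S^1$. By \eqref{lin}, $R_0$ annihilates the tensors
\begin{equation}\label{R0}
r_k^{-1}(|dy_k|^2-\Theta^2),\qquad b\,\Theta\ \text{ with }\dv db=0,\qquad\mathcal L_Y\eta\ \text{ with $Y$ a vector field on }\R^{1+3}.
\end{equation}

\begin{lemma}\label{initial}
We have $\bar g-g_j\in\Sigma^{1,0}$ on $C_j(3\delta)$, and $\Ric(\bar g)\in\Sigma^{1,3}$.
\end{lemma}

\begin{proof}
In the cone, for $r\geq2$, expanding \eqref{gbar} gives
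\[
\bar g-g_j\in w_1+\Sigma^{1,1},\qquad w_1=\sum_{k\ne j}r_k^{-1}(|dy_k|^2-\Theta_{\sigma_j}^2)+2b_j\Theta_{\sigma_j}\in\Sigma^{1,0}.
\]
For $r\le2$ the difference has order $1$. Since $R_0w_1=0$, the part of $\Ric(\bar g)$ which is linear in $\bar g-g_j$ lies in $\Sigma^{1,3}$. The rest lies in $\Sigma^{2,2}\subset\Sigma^{1,3}$. Outside the cones we expand in $\bar g-\eta-\Theta^2$ and $f$. The linear terms are $O(s^{-4})$ by \eqref{R0} and $\dv f=0$, and so are the nonlinear terms. Derivatives are estimated in the same way.
\end{proof}

\paragraph{The advanced potential.}
For functions on $\R^{1+3}$, define
\[
\Box^{-1}F(t,x)=-\frac1{4\pi}\int_{\R^3}\frac{F(t+|z|,x+z)}{|z|}\,dz .
\]
For such functions, $\Sigma^{k,b}$ is defined with ordinary derivatives in $y$. The next lemma is proved in the Appendix.

\begin{lemma}\label{adv}
For $k\ge0$, the operator $\Box^{-1}$ maps $\Sigma^{k,5/2}$ to $\Sigma^{k,1/2}$, and $\Sigma^{k,7/2}$ to $\Sigma^{k,1}$. If $u\in\Sigma^{k,1/2}$, then $u=\Box^{-1}\Box u$.
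\end{lemma}

\paragraph{Cauchy theory.}
We use the classical local theory of quasilinear wave systems \cite{HKM}, on slices of bounded geometry. For data and sources in $H^\infty$, equation \eqref{red} below has a unique local solution in $H^\infty$, in either time direction. It can be continued as long as it stays small in $H^7\times H^6$.

\section{Existence of Multi-Solitons}\label{s3}

The proof of Theorem~\ref{thm} rests on two propositions. The first is proved in Section~\ref{s5}.

\begin{proposition}[Approximate solution]\label{approx}
There is a metric $\hat g$ such that $\Ric(\hat g)$ is negligible and $\hat g-\bar g\in\Sigma^{1,-1/4}$. Outside $\bigcup_jC_j(2\delta)$ we have $\hat g-\bar g\in\Sigma^{1,1/2}$.
\end{proposition}

In this section and in Section~\ref{s6}, $\nabla$, $\Rm$ and $L$ refer to $\hat g$. We write
\[
\norm{h(t)}_{m}=\sum_{l\le m}\norm{\nabla^lh}_{L^2(M_t)},
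\]
where time derivatives are included. For $g=\hat g+h$, let $W$ be the one-form of the wave map gauge,
\[
W_N=g_{NR}\,g^{PQ}\big(\Gamma(g)^R_{PQ}-\Gamma(\hat g)^R_{PQ}\big).
\]
Its linearization is $Bh$. For each integer $n$, consider the equation $\Ric(g)-\delta_g^*W=(1-\chi(t-n))\Ric(\hat g)$. By \eqref{lin} it reads
\begin{equation}\label{red}
g^{PQ}\nabla_P\nabla_Qh+2\Rm(h)=2\chi(t-n)\Ric(\hat g)+\mathcal Q(h,\nabla h).
\end{equation}
The terms of $\mathcal Q$ are either at least quadratic, or linear in $h$ with negligible coefficients. Let $h_n$ be the solution which vanishes for $t\ge n+2$. It is invariant, by uniqueness.

\begin{proposition}[Uniform Estimates]\label{unif}
There is $T_0$ such that every $h_n$ exists for $t\ge T_0$ and satisfies $|h_n|+|\nabla h_n|\le1/t$. Moreover $\norm{h_n(t)}_m\le C_{m,K}\,t^{-K}$ for all $m$ and $K$, with constants independent of $n$.
\end{proposition}

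This is proved in Section~\ref{s6}, together with the following energy inequality.

\begin{lemma}\label{basic}
Let $g=\hat g+h$ with $|h|+|\nabla h|\le1/t$. Let $w$ be an $H^\infty$ tensor with $g^{PQ}\nabla_P\nabla_Qw=F$ for $t\geq T_0$. There is a quantity $\cM(t)\simeq\norm{\nabla w}_{L^2}+t^{-1}\norm w_{L^2}$ such that
\[
|\cM'|\le C\big(t^{-1}\cM+\norm F_{L^2}\big),
\]
where $C$ depends only on the rank of $w$. The same bound holds for $-\cM'$ if all norms are restricted to $\Omega_R=\{t\le R/8,\ |x|\ge R-2t\}$, uniformly in $R$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm}]
\emph{Step 1: Convergence.}
By Proposition~\ref{unif} and Ascoli's theorem, a subsequence of $h_n$ converges in $C^\infty_{\rm loc}$. The limit $h$ satisfies the same bounds, and $g=\hat g+h$ solves $\Ric(g)=\delta_g^*W$.

\emph{Step 2: The gauge condition.}
Applying $B$ gives $\Box_gW+\Ric(g)(W)=0$. Since $h$ and $\Ric(g)$ decay rapidly, this equation has the form
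\[
g^{PQ}\nabla_P\nabla_QW=F,\qquad|F|\lesssim t^{-3}(|W|+|\nabla W|).
\]
Lemma~\ref{basic} gives $\cM(t)\le(t'/t)^C\cM(t')$ for $t'\ge t$. Now $\cM(t')$ decays faster than any power, so $W=0$. Hence $g$ solves \eqref{eve}.

\emph{Step 3: Finite speed of propagation.}
On $\Omega_R$ we have $s\simeq\rho\gtrsim R\gtrsim t$ and $|\Rm|\lesssim t^{-2}$. The limit of \eqref{red} thus gives
\[
|g^{PQ}\nabla_P\nabla_Qh|\lesssim t^{-1}|\nabla h|+t^{-2}|h|+|\Ric(\hat g)|.
\]
The source, and the data at $t=R/8$, are $O(R^{-K})$ in $L^2$ for all $K$. Lemma~\ref{basic} on $\Omega_R$ loses only a fixed power of $R$. Therefore $\norm{h(t)}_{L^2(|x|\ge R)}=O(R^{-K})$ for all $K$, uniformly for $t\le R/8$. Combining this with the decay in $t$ and interpolating with the bounds on higher derivatives, we find that $h$ is negligible. The first two properties follow from Proposition~\ref{approx} and Lemma~\ref{initial}.

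\emph{Step 4: Completeness.}
Let $p$ be the tangent vector of a future inextendible causal geodesic. We have $|p|\simeq p^t:=dt(p)$, so $t\to\infty$ along the geodesic. It suffices to show that $p^t$ is bounded.

Fix a small $\varepsilon\in(0,\delta)$. Let $U_j=\chi_j\partial_{\tau_j}+(1-\chi_j)u_j^{\rm h}$, where the superscript denotes the $\Theta$-horizontal lift. Outside $\bigcup_{k\ne j}C_k(\varepsilon)$, the field $U_j$ is uniformly timelike and $|\mathcal L_{U_j}g|\lesssim s^{-7/4}$. In this region $E_j=-g(p,U_j)$ is comparable to $p^t$, and
\begin{equation}\label{Ej}
\Big|\frac d{dt}\log E_j\Big|\lesssim t^{-7/4}.
\end{equation}

Suppose that the geodesic leaves $C_j(\varepsilon)$ above the point $A\in\R^{1+3}$ and next enters $C_k(\varepsilon)$, $k\neq j$, above $A'$. Let $t<t'$ be the corresponding times. In between, the connection coefficients are $O(s^{-7/4})$. Hence the projection of $p/p^t$ equals $(A'-A)/(t'-t)+o(1)$ as $t\to\infty$. Write $A=\tau(u_j+O(\varepsilon))$ and $A'=\tau'(u_k+O(\varepsilon))$, and put $\gamma_{jk}=-\eta(u_j,u_k)>1$. At $A'$ we get
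\[
\frac{E_j-E_k}{p^t}=\frac{\eta(u_k-u_j,A'-A)}{t'-t}+o(1)=\big(\gamma_{jk}-1+O(\varepsilon)\big)\frac{\tau+\tau'}{t'-t}+o(1).
\]
This is positive if $\varepsilon$ is small and $t$ is large. Now follow the energy $E_j$ of the last cone visited, or $E_1$ if there is none. It obeys \eqref{Ej}, and at late times it decreases whenever the index changes. It is therefore bounded, and so is $p^t$.
\end{proof}

\section{Properties of the profile}\label{s4}

In this section $\nabla$ and $\Rm$ refer to $\TN$, and $\zeta=1-\chi(r)$. We view tensors of $\R\times\TN$ as tensors on $\TN$ depending on $\tau$. For $g_j$ we have
\[
L=-\partial_\tau^2-H,\qquad H=\nabla^*\nabla-2\Rm .
\]
The curvature term acts only on the purely spatial components. On functions and one-forms we put $H=\nabla^*\nabla$.

For a function $\varphi$ we have $\Delta_\TN\varphi=V^{-1}\Delta_y\varphi$ and $\int_\TN|\nabla\varphi|^2=4\pi\int_{\R^3}|\partial_y\varphi|^2$. The inequalities of Hardy and Kato thus give, for tensors of any rank,
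\begin{equation}\label{hardy}
\int_\TN(1+r)^{-2}|w|^2\lesssim\int_\TN|\nabla w|^2 .
\end{equation}
Let $\cH$ be the completion of $C_c^\infty$ for the norm $\norm{\nabla w}_{L^2}$. The Newton potential on $\R^3$ maps $S^{5/2}$ to $S^{1/2}$ and $S^{7/2}$ to $S^1$; this is the static case of the computation in the Appendix.

\begin{lemma}\label{reg}
If $u\in\cH$ and $Hu\in S^{7/2}$, then $u\in S^1$.
\end{lemma}

\begin{proof}
By \eqref{hardy}, the mean of $|u|^2$ on $r\simeq R$ is $O(1/R)$. Rescaled interior estimates for the static form of \eqref{far} give $u\in S^{1/2}$. Then \eqref{far} gives $\Delta_y(\zeta u)\in S^{7/2}$. Since $\zeta u$ tends to zero at infinity, it is the Newton potential of its Laplacian.
\end{proof}

\subsection{Kernel}

The functions $y^i$ are smooth and harmonic on $\TN$. Their Hessians
\[
Z_i=\nabla^2y^i\in S^2,\qquad i=1,2,3,
\]
are trace free, divergence free and satisfy $HZ_i=0$. They are linearly independent, because $|\nabla(a\cdot y)|^2=|a|^2/V$ is not constant when $a\neq0$.

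\begin{lemma}\label{kernel}
On symmetric two-tensors, the quadratic form of $H$ is nonnegative on $\cH$. Its null space is spanned by $Z_1,Z_2,Z_3$.
\end{lemma}

\begin{proof}
The form equals $\norm{\nabla w}_{L^2}^2$ on the components containing $d\tau$ and on the spatial trace. For the trace-free spatial part we use the reduction of Hawking and Pope \cite{HP}. The forms $\omega_i=\Theta_\sigma\wedge dy^i-\sigma V*dy^i$ are parallel and invariant, and they trivialize $\Lambda^+$ for a suitable orientation. A trace-free symmetric tensor is uniquely a sum of contractions $\sum\omega_i\circ\beta_i$ with $\beta_i\in\Lambda^-$. The Lichnerowicz Laplacian commutes with contraction by parallel tensors, and it is the Hodge Laplacian on forms. So the quadratic form is a positive multiple of $\sum\norm{d\beta_i}_{L^2}^2$.

An element of the null space solves $Hw=0$, so it tends to zero at infinity by Lemma~\ref{reg}. It remains to show that the closed invariant forms $\beta\in\Lambda^-$ which tend to zero span at most a line. The contraction of $\beta$ with the generator of the circle is closed, hence equal to $d\varphi$ for a smooth invariant function $\varphi$. Thus
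\[
\beta=\Theta_\sigma\wedge d\varphi+\sigma V*d\varphi,\qquad 0=d\beta=\sigma\,\Delta_y(V\varphi)\,dy^1\wedge dy^2\wedge dy^3 .
\]
The harmonic function $V\varphi$ on $\R^3\setminus\{0\}$ is $O(1/r)$ at the origin and $o(r)$ at infinity. It is therefore a combination of $1$ and $1/r$, and $d\varphi$ is a multiple of $d(V^{-1})$.
\end{proof}

\subsection{Coercivity}

Fix compactly supported spatial symmetric tensors $K_i$ with $\int\langle K_i,Z_l\rangle=\delta_{il}$.

\begin{lemma}\label{coer}
There are $c,C>0$ such that, for all symmetric two-tensors $w\in\cH$,
\[
\int|\nabla w|^2-2\langle\Rm(w),w\rangle\ \ge\ c\int|\nabla w|^2-C\sum_i\Big(\int\langle K_i,w\rangle\Big)^2 .
\]
\end{lemma}

\begin{proof}
Otherwise, since the form is nonnegative, there is a sequence of unit vectors of $\cH$ along which the form and the three integrals tend to zero. The curvature term is weakly continuous on $\cH$, by \eqref{hardy} and $\Rm\in S^3$. A weak limit thus lies in the null space and is orthogonal to the $K_i$. It vanishes by Lemma~\ref{kernel}. The form then tends to $1$, a contradiction.
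\end{proof}

\subsection{Inversion}

\begin{lemma}\label{inv}
\textup{(a)} On symmetric two-tensors, there is a continuous linear map $F\mapsto(u,c)$ from $S^{7/2}$ to $S^1\times\R^3$ such that $Hu=F+c\cdot K$.

\textup{(b)} On one-forms, $H$ is an isomorphism from $S^{1/2}$ to $S^{5/2}$.

\textup{(c)} On functions, $H$ has a continuous linear right inverse from $S^{3/4}$ to $S^{-5/4}$.
\end{lemma}

\begin{proof}
By \eqref{hardy}, $S^{7/2}$ embeds in the dual of $\cH$. For (a), apply the Lax--Milgram theorem on the orthogonal of the $K_i$, then Lemma~\ref{reg} and the closed graph theorem. On functions and one-forms, the same argument solves $Hu=F\in S^{7/2}$ with no constraint.

For (b), a cut-off Newton potential of $\zeta F$ reduces the source from $S^{5/2}$ to $S^{7/2}$. Injectivity holds because $|u|^2$ is subharmonic when $Hu=0$.

For (c), solve $-\Delta_y\varphi=\zeta VF$ with the kernel $(4\pi|y-y'|)^{-1}$ minus its Taylor polynomial of degree one at $y=0$. This kernel is $O(|y|^2|y'|^{-3})$ for $|y'|\ge2|y|$. It follows that $\varphi=O((1+r)^{5/4})$, and interior estimates bound the derivatives. Then $F-H(\zeta\varphi)$ has compact support, and we solve for it as before.
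\end{proof}

\section{Modulation Theory}\label{s5}

We now prove Proposition~\ref{approx}. We impose no gauge condition. Instead we introduce an auxiliary one-form $G$, solve
\[
P(g,G):=\Ric(g)-\delta_g^*G=0
\]
to infinite order, and show afterwards that $G$ is negligible.

Call $(g,G)$ \emph{admissible} if $g-\bar g\in\Sigma^{1,-1/4}$ and $G\in\Sigma^{1,3/4}$. Suppose that $(g,G)$ and $(g+h,G+G')$ are admissible, with $h\in\Sigma^{k,b}$ and $G'\in\Sigma^{k,b+1}$. Then
\begin{equation}\label{exp}
P(g+h,G+G')-P(g,G)\in-\tfrac12\bar Lh+\bar\delta^*(\bar Bh-G')+\Sigma^{k+1,\,b+7/4}.
\end{equation}
Indeed, each remaining term contains $h$ or $G'$ and at least one more factor, coming from an admissible perturbation or from $\Ric(\bar g)$. It carries two derivatives in total, if a one-form counts for one and a curvature for two. By Lemma~\ref{initial}, on $C_j(3\delta)$ we may use the operators of $g_j$ in \eqref{exp}.

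For a symmetric tensor $e$, define the \emph{force} on the $j$-th body by
\[
\cF_{j,i}(e)(\tau)=\int_\TN\tilde\chi_j\,\langle e(\tau),Z_i\rangle .
\]
Since $Z_i\in S^2$ and $r\lesssim\tau$ in the integral, for $e\in\Sigma^{k,b}$ we have:
\begin{equation}\label{force}
\cF(e)\text{ has order }k\text{ if }b>1,\qquad\text{and order }k+b-1\text{ if }b<1 .
\end{equation}

The next three lemmas concern an admissible pair $(g,G)$. The first improves the error, up to the cokernel.

\begin{lemma}\label{param}
If $e=P(g,G)\in\Sigma^{k,5/2}$ with $k\ge1$, there are $h\in\Sigma^{k,1/2}$, $G'\in\Sigma^{k,3/2}$ and functions $c_j(\tau_j)\in\R^3$ of order $k$ such that
\[
P(g+h,G+G')\in\sum_jc_j\cdot K+\Sigma^{k+1/2,\,5/2}.
\]
Here the $j$-th term is supported near the $j$-th nut.
\end{lemma}

\begin{proof}
We take $G'=\bar Bh$. By \eqref{exp} and $\Sigma^{k+1,9/4}\subset\Sigma^{k+1/2,5/2}$, we must solve $\bar Lh=2e$ up to terms of the stated form.

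Let $h_0=2\zeta\,\Box^{-1}(\zeta e)$, computed on components. By Lemma~\ref{adv} and \eqref{far}, we have $h_0\in\Sigma^{k,1/2}$ and $e'=2e-\bar Lh_0\in\Sigma^{k,7/2}$. The tensor $\chi_je'$ has order $k$ with values in $S^{7/2}$. Lemma~\ref{inv}(a) gives $h_j$, of order $k$ with values in $S^1$, and $c_j'$ of order $k$, such that $-Hh_j=\chi_je'+c_j'\cdot K$. Then
\[
\bar L(\chi_jh_j)\in\chi_j^2e'+c_j'\cdot K+\Sigma^{k+2,1}+\Sigma^{k+1,3}.
\]
The first remainder comes from $\partial_\tau^2$ and from the cutoff, and the second from $\bar g-g_j$. Both lie in $\Sigma^{k+1/2,5/2}$. So does $(1-\sum\chi_j^2)e'$, which is supported where $\rho\simeq s$. We take $h=h_0+\sum\chi_jh_j$.
\end{proof}

Such corrections change the force by less than their own size.

\begin{lemma}\label{stable}
Let $k\geq1$, $b\in\{0,1/2\}$, $h\in\Sigma^{k,b}$ and $G'\in\Sigma^{k,b+1}$. Then $\cF(P(g+h,G+G'))-\cF(P(g,G))$ has order $k+1$. Moreover $\cF(\Ric(\bar g))$ has order $2$.
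\end{lemma}

\begin{proof}
Use \eqref{exp} with the operators of $g_j$. The remainder contributes a term of order $k+1$, by \eqref{force}. Since $HZ_i=0$ and $\dv Z_i=0$, the linear part contributes
\[
\frac12\int\tilde\chi\,\langle\partial_\tau^2h,Z_i\rangle+\frac12\int\langle h,[H,\tilde\chi]Z_i\rangle-\int Z_i(\nabla\tilde\chi,\,Bh-G').
\]
The last two integrands are supported where $r\simeq\tau$. Each of the three terms has order $k+1+b$. The argument is local to the cone, so it applies to $(g,G)=(g_j,0)$, $h=\bar g-g_j$ and $G'=0$. This gives the last assertion.
\end{proof}

The force is adjusted by accelerating the bodies. Let $\Lambda$ be the $L^2$ Gram matrix of the $Z_i$, which is invertible.

\begin{lemma}[Modulation]\label{mod}
Let $\alpha_j(\tau_j)\in\R^3$ have order $\kappa\ge7/4$, with $\kappa\ne2$. There is $h_\alpha\in\Sigma^{\kappa,-1}$, supported in the closures of the cones $C_j(2\delta)$, such that
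\[
e_\alpha:=P(g+h_\alpha,G)-P(g,G)\in\Sigma^{\kappa-3/4,\,5/2}
\]
and $\cF_j(e_\alpha)+\Lambda\alpha_j$ has order $\kappa+3/4$.
\end{lemma}

\begin{proof}
We work in one cone and sum the results. Since $\kappa>1$ and $\kappa\neq2$, there is $\xi(\tau)$ of order $\kappa-2$ with $\xi''=\alpha$. On $\R^{1+3}$ put
\[
Y=\chi_j\big(\xi\cdot\partial_y+(\xi'\cdot y)\,\partial_\tau\big),
\]
and let $h_\alpha$ be the pullback of $\mathcal L_Y\eta$ to $M$. On $C_j(\delta)$ the terms in $\xi'$ cancel, and
\[
h_\alpha=-2(\alpha\cdot y)\,d\tau^2 .
\]
Elsewhere on its support, $\rho\simeq s$ and $h_\alpha$ has order $\kappa-1$. Hence $h_\alpha\in\Sigma^{\kappa,-1}\subset\Sigma^{1,-1/4}$, and the new pair is admissible.

On $C_j(\delta)$, the operators of $g_j$ give $Lh_\alpha=2(\alpha''\cdot y)d\tau^2$ and $Bh_\alpha=(\alpha'\cdot y)d\tau-\alpha\cdot dy$. By \eqref{lin},
\[
D\Ric(h_\alpha)=-\alpha\cdot Z .
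\]
Outside $C_j(\delta)$ we have $R_0h_\alpha=0$ by \eqref{R0}. So $D\Ric(h_\alpha)\in\Sigma^{\kappa,2}$ everywhere. The remainder in \eqref{exp} lies in $\Sigma^{\kappa+1,3/4}$. Both classes are contained in $\Sigma^{\kappa-3/4,5/2}$. By \eqref{force}, the force of the remainder has order $\kappa+3/4$. Finally, $\int\tilde\chi\langle Z_i,Z_l\rangle-\Lambda_{il}$ has order $1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{approx}]
\emph{Step 1: Iteration.}
For $k=1,\frac65,\frac75,\dots$ we construct admissible pairs such that
\begin{equation}\label{ind}
P(g,G)\in\Sigma^{k,5/2}\qquad\text{and}\qquad\cF(P(g,G))\text{ has order }k+\tfrac34 .
\end{equation}
For $k=1$ we take $(\bar g,0)$ and use Lemmas~\ref{initial} and~\ref{stable}.

Assume \eqref{ind}. Apply Lemma~\ref{mod} with $\alpha_j=\Lambda^{-1}\cF_j(P(g,G))$ and $\kappa=k+3/4$, which never equals $2$. The error stays in $\Sigma^{k,5/2}$, and the force now has order $k+3/2$. Next apply Lemma~\ref{param}. The new error lies in $\sum c_j\cdot K+\Sigma^{k+1/2,5/2}$, and its force has order $k+1$ by Lemma~\ref{stable}. Since $\cF_j(c_j\cdot K)=c_j$, it follows from \eqref{force} that $c_j$ has order $k+1/2$. The new error thus lies in $\Sigma^{k+1/2,5/2}$. This proves \eqref{ind} for $k+1/5$.

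The corrections at step $k$ lie in $\Sigma^{k,-1/4}\times\Sigma^{k,3/4}$. Outside the cones $C_j(2\delta)$, the correction of the metric lies in $\Sigma^{k,1/2}$. Taking asymptotic sums, we obtain an admissible pair $(\hat g,G)$, with $\hat g-\bar g$ in the required classes. Comparing it with the $k$-th pair by \eqref{exp}, for every $k$, shows that $P(\hat g,G)$ is negligible.

\emph{Step 2: $G$ is negligible.}
By the Bianchi identity, $\Box_{\hat g}G+\Ric(\hat g)(G)$ is negligible. Also $\Ric(\hat g)\in\Sigma^{1,7/4}$. Suppose that $G\in\Sigma^{k,1/2}$, which is true for $k=1$. Then
\[
\Box_{\bar g}G\in\Sigma^{k+1,9/4}\subset\Sigma^{k+1/2,5/2}.
\]
By \eqref{far}, the components of $\zeta G$ satisfy $\Box(\zeta G)\in\Sigma^{k+1/2,5/2}+\Sigma^{k,7/2}$. Lemma~\ref{adv} gives
\[
G\in\Sigma^{k+1/2,1/2}+\Sigma^{k,1}.
\]
Therefore $(1-\sum\chi_j)G\in\Sigma^{k+1/2,1/2}$. It also follows that $\partial_\tau^2(\chi_jG)$ and $[\Box_{g_j},\chi_j]G$ lie in $\Sigma^{k+1/2,5/2}$. Hence
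\[
H(\chi_jG)=-\Box_{g_j}(\chi_jG)-\partial_\tau^2(\chi_jG)
\]
has order $k+1/2$ with values in $S^{5/2}$. Lemma~\ref{inv}(b) yields $\chi_jG\in\Sigma^{k+1/2,1/2}$. So $G\in\Sigma^{k+1/2,1/2}$. By induction $G$ is negligible, and so is $\Ric(\hat g)$.
\end{proof}

\section{Uniform Estimates}\label{s6}

Proposition~\ref{unif} follows from Lemma~\ref{basic} and the linear estimate below. We prove both after the bootstrap argument.

\begin{lemma}\label{linear}
There are $K_0$ and $T_1$ with the following property. Let $u$ be an $H^\infty$ symmetric two-tensor which vanishes for large $t$. If $\norm{Lu}_{L^2}\le t^{-K}$ for $t\ge t^\dagger\ge T_1$, with $K\ge K_0$, then $\norm{u}_1\le C_K\,t^{3-K}$ for $t\ge t^\dagger$.
\end{lemma}

\subsection{Bootstrap}

\begin{proof}[Proof of Proposition~\ref{unif}]
Write $h=h_n$. Fix $K\geq10$, large compared with $K_0$ and with the constants of Lemma~\ref{basic} for ranks at most $8$. Assume that
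\[
\norm{h(t)}_7\le t^{-K}\qquad\text{for }t\ge t^\dagger\ge T_0 .
\]
The Sobolev inequality $\norm{\nabla^lh}_{L^\infty}\lesssim\norm h_{l+3}$ gives $|h|+|\nabla h|\le1/t$ if $T_0$ is large. By \eqref{red}, $\norm{Lh}_{L^2}\lesssim t^{-2K}$. Lemma~\ref{linear} then gives $\norm h_1\lesssim t^{3-2K}$.

For $1\le l\le6$, commute \eqref{red} with $\nabla^l$. The linear commutator terms contain at most $l$ derivatives of $h$. In the nonlinear terms, each factor carries at most $l+1$ derivatives, and the total is at most $l+2$. Hence
\[
\norm{g^{PQ}\nabla_P\nabla_Q\nabla^lh}_{L^2}\lesssim\norm h_l+t^{-2K}.
\]
Integrating Lemma~\ref{basic} backward from $t=n+2$ loses one power of $t$ for each $l$. We obtain
\[
\norm{h(t)}_7\le Ct^{9-2K}\le\tfrac12t^{-K},
\]
if $T_0$ is large, independently of $n$. By continuity and the Cauchy theory, $h$ exists and satisfies the assumed bound for all $t\ge T_0$.

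The same computation improves any bound $\norm h_7\lesssim t^{-K'}$ with $K'\geq K$ to $\norm h_7\lesssim t^{9-2K'}$. So $\norm h_7$ decays faster than any power, uniformly in $n$. Suppose that this holds for $\norm h_l$, with $l\ge7$. Then, for all $K'$,
\[
\norm{g^{PQ}\nabla_P\nabla_Q\nabla^lh}_{L^2}\lesssim t^{-K'}\big(1+\norm{\nabla^{l+1}h}_{L^2}\big).
\]
Lemma~\ref{basic} gives the same decay for $\norm h_{l+1}$, and we conclude by induction.
\end{proof}

\subsection{Almost conservation}

The localized energy is associated with the vector field
\[
X=\sum_j\chi_j\,\gamma_j^{-1}\partial_{\tau_j}+\Big(1-\sum_j\chi_j\Big)\partial_t^{\rm h}.
\]
It is uniformly timelike and $Xt=1$. It plays the role of the sum of the localized functionals $E+v_j\cdot P$ in \cite{BGL}; see also \cite{MM2}. We have
\begin{equation}\label{geom}
|\nabla X|\lesssim t^{-1},\qquad|\Rm|\lesssim\rho^{-11/4},\qquad|\iota_X\Rm|\lesssim t^{-1}\rho^{-1},\qquad|\nabla_X\Rm|\lesssim t^{-1}\rho^{-2}.
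\end{equation}
Indeed, on $C_j(\delta)$ the field $X$ is parallel for $g_j$. The metrics, connections and curvatures of $\hat g$ and $g_j$ differ there by elements of
\begin{equation}\label{diff}
\Sigma^{1,-1/4},\qquad\Sigma^{1,3/4},\qquad\Sigma^{1,7/4}
\end{equation}
respectively. Outside these cones, $\rho\simeq s$ and the connection coefficients lie in $\Sigma^{0,7/4}$.

Let $\langle\cdot,\cdot\rangle$ be the positive metric on tensors induced by $\hat g+2\nu^\flat\otimes\nu^\flat$, where $\nu$ is the unit vector along $X$. Its covariant derivative is $O(1/t)$. Let $d\mu$ be the restriction of $\iota_X\mathrm{vol}_{\hat g}$ to $M_t$, and put
\[
\norm w^2=\int_{M_t}\big(|\nabla w|^2+\rho^{-2}|w|^2\big)\,d\mu .
\]
We treat two cases together.
\begin{itemize}
\item[(A)] The tensor $w$ has any rank, $g$ is as in Lemma~\ref{basic}, $\cV=0$ and $F=g^{PQ}\nabla_P\nabla_Qw$.
\item[(B)] The tensor $w$ is symmetric of rank two, $g=\hat g$, $\cV(w,w')=2\hat g(\Rm(w),w')$ and $F=Lw$.
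\end{itemize}
The form $\cV$ is symmetric. Define
\[
J^P=g^{PQ}\langle\nabla_Qw,\nabla_Xw\rangle-\tfrac12X^P\big(g^{QR}\langle\nabla_Qw,\nabla_Rw\rangle-\cV(w,w)\big),\qquad\cE(w)=-\int_{M_t}dt(J)\,d\mu .
\]
Decompose $g^{-1}$ along $X$ and the tangent space of $M_t$, and let $q$ be its purely tangential part. The mixed terms cancel, so that
\begin{equation}\label{energy}
\cE(w)=\frac12\int_{M_t}\Big(|g^{tt}|\,|\nabla_Xw|^2+q^{ab}\langle\nabla_aw,\nabla_bw\rangle-\cV(w,w)\Big)d\mu .
\end{equation}
The form $q$ is the inverse metric of the quotient by $X$, so it is uniformly positive. For the metric $g_j$, project $M_t$ to $\TN$ along $\partial_\tau$. Then $q$ is the inverse of $g_\TN$, and $d\mu$ is $\gamma_j^{-1}$ times the volume form of $\TN$.

\begin{lemma}\label{almost}
In both cases, $\big|\frac d{dt}\cE(w)\big|\lesssim t^{-1}\norm w^2+\norm F_{L^2}\norm w$.
\end{lemma}

\begin{proof}
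We compute $\nabla_PJ^P-\langle F,\nabla_Xw\rangle$. Derivatives of $X$, of $g$ and of the positive metric contribute $O(t^{-1})(|\nabla w|^2+\rho^{-2}|w|^2)$. Commuting $\nabla_P$ with $\nabla_X$ contributes $O(|\iota_X\Rm|\,|w||\nabla w|)$. The difference $\cV(w,\nabla_Xw)-2\langle\Rm(w),\nabla_Xw\rangle$ has the same bound, since in it $\nu$ is contracted with an index of the curvature. Differentiating $\cV$ contributes $O(|\nabla_X\Rm|\,|w|^2)$. We conclude by \eqref{geom} and the divergence theorem.
\end{proof}

\subsection{Coercivity}

Near the $j$-th nut we identify $M_t$ with a part of $\TN$ as above, and put $\ell_{j,i}(w)=\int_\TN\langle K_i,w\rangle$, using the metric of Section~\ref{s4}.

\begin{lemma}\label{multi}
For $t$ large, depending on the rank, we have $\cE(w)\ge c\norm w^2$ in case \textup{(A)}. In case \textup{(B)}, we have $\cE(w)\ge c\norm w^2-C|\ell(w)|^2$.
\end{lemma}

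\begin{proof}
Take a partition $\phi_0^2+\sum_j\phi_j^2=1$ on $M_t$, where $\phi_j$ is a function of $\log r_j/\log t$, equal to $1$ for $r_j\le t^{1/4}$ and to $0$ for $r_j\ge t^{1/2}$. Then $|\nabla\phi_j|\lesssim(\rho\log t)^{-1}$. By the IMS formula, the last two terms of \eqref{energy} equal the sum of their values on the tensors $\phi_jw$, $0\le j\le N$, up to $o(1)\norm w^2$.

On the support of $\phi_j$, $j\ge1$, by \eqref{diff} we may replace $g$ and $\hat g$ by $g_j$, with an error $o(1)\norm w^2$. We then apply \eqref{hardy}, and Lemma~\ref{coer} in case (B).

On the support of $\phi_0$, the connection coefficients are $O(\rho^{-7/4})=o(\rho^{-1})$ and the curvature is $o(\rho^{-2})$. We apply Hardy's inequality on $\R^3$ to the components of $\phi_0w$, once for each center $v_jt$.

Summing these bounds controls $\rho^{-1}w$ and the tangential derivatives. The first term of \eqref{energy} controls $\nabla_Xw$.
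\end{proof}

\begin{proof}[Proof of Lemma~\ref{basic}]
Put $\cM^2=\cE(w)+t^{-2}\norm w_{L^2}^2$ in case (A). We have $\norm w\lesssim\cM$, by Lemma~\ref{multi} for large $t$ and trivially on bounded time intervals. Differentiating along $X$ gives
\begin{equation}\label{L2}
\Big|\frac d{dt}\norm w_{L^2}\Big|\lesssim\norm{\nabla w}_{L^2}+t^{-1}\norm w_{L^2}.
\end{equation}
Together with Lemma~\ref{almost}, this proves the first assertion. On $\Omega_R$, the bound $\norm w\lesssim\cM$ follows from $\rho\gtrsim t$. The lateral boundary of $\Omega_R$ is spacelike, and the region shrinks backward in time. The boundary terms therefore have the favorable sign.
\end{proof}

\subsection{The zero modes}

The tensors $Z_i$ solve $LZ_i=0$ only up to $O(1/t)$. A polynomial estimate requires an error $O(t^{-2})$, so we correct them.

\begin{lemma}\label{modes}
There are symmetric tensors $\hat Z_{j,i}$, supported in the closure of $C_j(\delta)$, such that
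\[
\norm{\hat Z_{j,i}}\lesssim1,\qquad\norm{L\hat Z_{j,i}}_{L^2}\lesssim t^{-2},\qquad|\cE(w,\hat Z_{j,i})|\lesssim t^{-1}\norm w ,
\]
where $\cE(\cdot,\cdot)$ is the bilinear form of case \textup{(B)}. The matrix $\ell(\hat Z)$ equals the identity up to $O(1/t)$.
\end{lemma}

\begin{proof}
Since $\Box_{g_j}y^i=0$, \eqref{diff} gives $\chi_j\Box_{\hat g}y^i\in\Sigma^{1,3/4}$. By Lemma~\ref{inv}(c) there is $\varphi$, of order $1$ with values in $S^{-5/4}$, such that $H\varphi=\chi_j\Box_{\hat g}y^i$. On $C_j(\delta)$,
\[
\Box_{\hat g}(y^i+\varphi)=-\partial_\tau^2\varphi+(\Box_{\hat g}-\Box_{g_j})\varphi\in\Sigma^{3,-5/4}+\Sigma^{2,1/2}\subset\Sigma^{2,-1/4}.
\]
Define
\[
\hat Z=\tilde\chi_j\,\nabla^2(y^i+\varphi)\in\tilde\chi_jZ_i+\Sigma^{1,3/4}.
\]
As $\Ric(\hat g)$ is negligible, $L\nabla^2(y^i+\varphi)$ equals $\nabla^2\Box_{\hat g}(y^i+\varphi)\in\Sigma^{2,7/4}$ up to a negligible tensor. The commutator with $\tilde\chi_j$ is supported where $\rho\simeq t$ and is $O(t^{-15/4})$. Since $\rho^{-7/4}$ is square integrable, we get $\norm{L\hat Z}_{L^2}\lesssim t^{-2}$.

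For the same reason $\norm{\hat Z-\tilde\chi_jZ_i}\lesssim1/t$. This gives the claims on $\norm{\hat Z}$ and $\ell(\hat Z)$. In $\cE(w,\tilde\chi_jZ_i)$ we may replace $\hat g$ by $g_j$, with an error $O(t^{-1})\norm w$, by \eqref{diff} and $Z_i\in S^2$. For $g_j$ we use $\partial_\tau Z_i=0$ and $HZ_i=0$. After integration by parts, only terms containing derivatives of $\tilde\chi_j$ remain. They are $O(t^{-3/2})\norm w$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{linear}]
For large $t$, there is a unique $\lambda(t)\in\R^{3N}$ such that $\ell(u-\lambda(t)\cdot\hat Z)=0$ on $M_t$. At a given time $t_0$, put $w=u-\lambda(t_0)\cdot\hat Z$, with the coefficients frozen. Define
\[
\mathcal D(t_0)^2=\cE(w)(t_0)+t_0^{-2}|\lambda(t_0)|^2 .
\]
By Lemma~\ref{multi}, $\mathcal D\simeq\norm w+|\lambda|/t$. Differentiating the orthogonality condition gives $\ell(\hat Z)\lambda'=\frac d{dt}\ell(w)$ at $t_0$. As the $K_i$ have compact support, it follows that $|\lambda'|\lesssim\norm w$. By the chain rule, at $t_0$,
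\[
\frac d{dt}\mathcal D^2=\frac d{dt}\cE(w)-2\,\cE(w,\lambda'\cdot\hat Z)+\frac d{dt}\big(t^{-2}|\lambda|^2\big).
\]
Lemma~\ref{modes} gives $\norm{Lw}_{L^2}\lesssim\norm{Lu}_{L^2}+t^{-2}|\lambda|$. Lemmas~\ref{almost} and~\ref{modes} then yield
\[
\Big|\frac d{dt}\mathcal D^2\Big|\le2C_0\,t^{-1}\mathcal D^2+C\norm{Lu}_{L^2}\,\mathcal D .
\]
Since $\mathcal D$ vanishes for large $t$, we obtain, for $K>C_0+1$,
\[
\mathcal D(t)\lesssim\int_t^\infty\Big(\frac{t'}t\Big)^{C_0}t'^{-K}\,dt'\lesssim t^{1-K}.
\]
Hence $\norm{\nabla u}_{L^2}\lesssim\norm w+|\lambda|\lesssim t^{2-K}$. Integrating \eqref{L2} for $u$ gives $\norm u_{L^2}\lesssim t^{3-K}$, provided $K_0$ is large enough.
\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{adv}]
Let $F\in\Sigma^{k,b}$ with $b\in\{5/2,7/2\}$. Using the cutoffs $\chi_j$, write $F$ as a sum of functions each of which satisfies, for one index $j$ and on the whole half-space,
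\begin{equation}\label{oneline}
|\partial_\tau^l\partial_y^aF|\lesssim s^{-k-l}\langle y\rangle^{-b-a},\qquad(\tau,y)=(\tau_j,y_j).
\end{equation}
Conversely, for any $b\ge0$ these bounds imply $F\in\Sigma^{k,b}$, because $\langle y_j\rangle\simeq s$ outside $C_j(\delta)$. So we may assume \eqref{oneline}. The advanced fundamental solution is Lorentz invariant, hence
\[
\Box^{-1}F(\tau,y)=-\frac1{4\pi}\int\frac{F(\tau+|y-y'|,y')}{|y-y'|}\,dy' .
\]
On the future light cone of a point, $t+|x|$ does not decrease. Thus $s'\gtrsim s\gtrsim\langle y\rangle$ at the points of integration. Derivatives in $\tau$ fall on $F$, and each gains $s^{-1}$.

For derivatives in $y$, split the integral with $\chi(4|y-y'|/\langle y\rangle)$. In the part where $|y-y'|\le\langle y\rangle/2$, use the variable $z=y'-y$. Derivatives then fall on $F$ or on the cutoff, and each gains $\langle y\rangle^{-1}$. In the other part, derivatives fall on the kernel, on the cutoff or on the time argument of $F$. Each again gains $\langle y\rangle^{-1}$. Therefore
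\[
|\partial_\tau^l\partial_y^a\Box^{-1}F|\lesssim s^{-k-l}\langle y\rangle^{-a}\int\frac{\langle y'\rangle^{-b}}{|y-y'|}\,dy'\lesssim s^{-k-l}\langle y\rangle^{-a-\min(b-2,1)} .
\]

Finally, let $u\in\Sigma^{k,1/2}$. Express $u(t,x)$ by Kirchhoff's formula from the time $t+R$. For large $R$, we have $\rho\gtrsim R$ on the sphere $|x'-x|=R$ at that time. There $|u|+R|\partial u|\lesssim R^{-1/2}$. The boundary terms thus vanish as $R\to\infty$, and $u=\Box^{-1}\Box u$.
\end{proof}

\end{document}
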